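# A proof of Oliver's $p$-group conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Oliver's conjecture that, for $p$ odd, the Thompson subgroup of a finite $p$-group $S$ lies in the Oliver subgroup $\mathfrak X(S)$. We also prove the stronger Quadratic Conjecture of Green, Héthelyi and Mazza: a finite $p$-group with a faithful $F$-module has a non-trivial central element acting quadratically on it. The proof extends Thompson's replacement argument from subgroups to real-valued filtrations of the module. It is elementary and does not use the classification of finite simple groups.

## 1. Introduction

All groups are finite. Let a $p$-group $G$ act faithfully on an abelian $p$-group $V$, written additively. A subgroup $A\le G$ is *quadratic* if $[V,A,A]=0$. It is an *offender* if it is non-trivial, abelian, and
$$|A|\,|C_V(A)|\ge |V|.$$
An $\mathbb F_pG$-module with an elementary abelian offender is an *$F$-module*.

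Quadratic action is what $p$-stability is designed to exclude; see Héthelyi, Szőke and Zalesski [HSZ]. Thompson's replacement theorem [Th] links it to the Thompson subgroup by showing that every offender contains a quadratic offender. That theorem does not produce a *normal* quadratic subgroup. The conjectures below concern this gap.

Let $S$ be a $p$-group. Let $J_e(S)$, respectively $J_o(S)$, be the subgroup generated by the elementary abelian, respectively abelian, subgroups of largest order. A *$k$-series* is a chain $1=Q_0\le\dots\le Q_n$ of normal subgroups of $S$ with
$$[\Omega_1(C_S(Q_{i-1})),Q_i;k]=1\qquad(1\le i\le n),$$
where $Q_i$ is repeated $k$ times in the commutator. The largest subgroup reached by a $(p-1)$-series is the *Oliver subgroup* $\mathfrak X(S)$ [O1]. The largest subgroup reached by a $2$-series is denoted $\mathcal Y(S)$ [GHM2, Lemma 2.1]. For odd $p$ we have $\mathcal Y(S)\le\mathfrak X(S)$.

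* **Oliver's conjecture** [O1, Conjecture 3.9]. If $p$ is odd, then $J_e(S)\le\mathfrak X(S)$.
* **The strong form** [GHM2, Conjecture 1.3], also raised in [L]. Always $J_e(S)\le \mathcal Y(S)$.
* **The Quadratic Conjecture** [GHM2, Conjecture 1.4]. If $V$ is a faithful $F$-module for a $p$-group $G$, then some $z\in Z(G)$ of order $p$ satisfies $(z-1)^2V=0$.

### Previous results

Put $G=S/\mathfrak X(S)$. Green, Héthelyi and Lilienthal [GHL] restated Oliver's conjecture in terms of $G$-modules and proved it when $G$ has class at most $2$. Green, Héthelyi and Mazza [GHM1] proved it when $G$ has class at most $4$, is metabelian, has maximal class, or has rank at most $p$. In [GHM2] they proved the Quadratic Conjecture for further families, including the Sylow subgroups of symmetric and general linear groups.

Lynd [L] found $2$-subnormal quadratic offenders for $p\ge5$, and proved Oliver's conjecture when $G$ has class at most $\log_2(p-2)+1$. Most recently, Duan and An proved the Quadratic Conjecture for groups of maximal class [DA1] and for groups of class at most $p+2$ [DA2]. Many of these proofs use weakly closed quadratic subgroups. Green and Lynd [GrL] showed that the existence of such a subgroup is not enough in general.

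### New results

We prove all three conjectures.

**Theorem A.** *Let $p$ be any prime, $V$ an abelian $p$-group, and $G\le\operatorname{Aut}(V)$ a $p$-group containing an offender. Then there is a subgroup $1\neq Q\le\Omega_1(Z(G))$ with $[V,Q,Q]=0$ which is normalised by $N_{\operatorname{Aut}(V)}(G)$.*

**Theorem B.** *For every $p$-group $S$, the subgroup $\mathcal Y(S)$ contains $J_e(S)$, $J_o(S)$ and the Baumann subgroup $C_S(\Omega_1(Z(J_e(S))))$. In particular, $J_e(S)\le\mathfrak X(S)$ for odd $p$.*

It follows that, for Thompson factorisation, quadratic action need only be excluded for central elements.

**Corollary C.** *Let $X$ be a group, $S$ a Sylow $p$-subgroup, and $V$ a normal elementary abelian $p$-subgroup of $X$. If no non-identity element of $Z(S/C_S(V))$ acts quadratically on $V$, then $X=C_X(V)N_X(J_e(S))$.*

Oliver [O1] showed that his conjecture implies the existence and uniqueness of centric linking systems for saturated fusion systems at odd primes. That theorem has since been proved by other methods [C, O2, GlL]. Theorem B completes Oliver's original route to it.

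A second, independent argument removes the requirement that the offender be abelian, at the cost of a weaker conclusion.

**Theorem D.** *Let $p$ be odd and let $V$ be a faithful finite $\mathbb F_pG$-module for a $p$-group $G$. Suppose that $|H||C_V(H)|\ge|V|$ for some subgroup $1\ne H\le G$, not necessarily abelian. Then some $z\in Z(G)$ of order $p$ satisfies $(z-1)^4V=0$.*

### Method

A quadratic offender gives a two-step filtration of $V$. We extend the offender inequality to all real-valued filtrations. Filtrations can be averaged, and this yields an invariant one satisfying the inequality (Section 4). A replacement argument then finds a non-trivial invariant subgroup whose commutators send the top of the filtration to the bottom (Sections 5 and 6). That subgroup is quadratic.

The averaging step combines the measuring argument of Chermak and Delgado [CD] with the least-norm idea of Kempf's theory of instability [K]. The replacement step generalises arguments of Thompson [Th] and Timmesfeld [Ti]. We prove everything that we need from these sources.

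## 2. Classical replacement

The following lemma is Thompson's argument.

**Lemma 1.** *Let an abelian $p$-group $A$ act on an abelian $p$-group $M$, with $[M,A,A]\ne0$. Then there are proper subgroups $B<A$ and $W<M$ such that $[W,B]=0$ and $|B||W|=|A||C_M(A)|$.*

*Proof.* Put $C=C_M(A)$ and $C'/C=C_{M/C}(A)$. By hypothesis $C'\ne M$, so there is $v\notin C'$ with $[v,A]\le C'$. The map $a\mapsto(a-1)v+C$ is a non-zero homomorphism $A\to C'/C$. Let $B$ be its kernel and $W/C$ its image. For $a\in A$ and $b\in B$,
$$(b-1)(a-1)v=(a-1)(b-1)v=0.$$
Hence $[W,B]=0$. Also $W\le C'<M$ and $|A:B|=|W:C|$. ∎

In particular, **an offender $A$ of least order is quadratic**. Otherwise Lemma 1 gives $|B||W|\ge|V|$ with $W<V$. Then $B\neq1$, and $B$ is a smaller offender.

## 3. Heights

In Sections 3–6, $V$ and $G$ are as in Theorem A, and $\Gamma=N_{\operatorname{Aut}(V)}(G)$. Write $\ell(X)=\log_p|X|$.

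A *height* is a function $\nu:V\setminus\{0\}\to[0,\infty)$, extended by $\nu(0)=-\infty$, such that
$$\nu(u-v)\le\max\{\nu(u),\nu(v)\}\qquad(u,v\in V).$$
Equivalently, $V_t=\{v:\nu(v)\le t\}$ is a subgroup for every real $t$. Note that $V_t=0$ for $t<0$. Put
$$V_{<t}=\{v:\nu(v)<t\},\qquad \operatorname{gr}_tV=V_t/V_{<t},\qquad \operatorname{gr}V=\bigoplus_t\operatorname{gr}_tV.$$
For $v\ne0$, let $\bar v$ be the image of $v$ in $\operatorname{gr}_{\nu(v)}V$.

For $s\ge0$ define
$$G_s=\{g\in G:(g-1)V_t\subseteq V_{t-s}\text{ for all }t\in\mathbb R\}.$$
Then $G_0$ is the stabiliser of $\nu$ in $G$. Each $G_s$ is a normal subgroup of $G_0$, being the kernel of its action on the groups $V_t/V_{t-s}$.

The *depth* of $g\ne1$ is the least value of $\nu(v)-\nu((g-1)v)$ over all $v$ with $(g-1)v\neq0$. Thus $g\in G_s$ exactly when its depth is at least $s$. In particular $G_s=1$ for $s>\max\nu$.

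Define the *cost*, *energy* and *weight* of $\nu$ by
$$c(\nu)=\sum_t t\,\ell(\operatorname{gr}_tV),\qquad e(\nu)=\sum_t t^2\,\ell(\operatorname{gr}_tV),\qquad w(\nu)=\int_0^\infty\ell(G_s)\,ds.$$
We also have $c(\nu)=\int_0^\infty\ell(V/V_t)\,dt$. Objects attached to heights $\nu'$ and $\nu^*$ are written $V'_t,G'_s$ and $V^*_t,G^*_s$.

Let $d_1<\dots<d_n$ be the positive depths that occur. Put $d_0=0$, $N_i=G_{d_i}$ and $N_{n+1}=1$. Then
$$G_s=N_i\quad\text{for }d_{i-1}<s\le d_i,\qquad\qquad w(\nu)=\sum_{i=0}^n d_i\,\ell(N_i/N_{i+1}).\tag{1}$$

The group $\Gamma$ acts on heights by $(\gamma\nu)(v)=\nu(\gamma^{-1}v)$. This replaces $V_t$ by $\gamma V_t$ and $G_s$ by $\gamma G_s\gamma^{-1}$, so it preserves $c$, $e$ and $w$.

**Lemma 2.** *The functions $c,e,w$ are continuous. The set $\mathcal K_1$ of heights of cost $1$ is compact. If $\mu$ is the maximum of $w$ on $\mathcal K_1$, then*
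$$\mu\ge1\qquad\text{and}\qquad w(\nu)\le\mu\,c(\nu)\ \text{ for every height }\nu.\tag{2}$$

*Proof.* Heights form a closed subset of $\mathbb R^{V\setminus\{0\}}$. Suppose $|\nu-\nu'|\le\eta$ on $V\setminus\{0\}$. Then $V_t\le V'_{t+\eta}$ and $G_{s+2\eta}\le G'_s$, and likewise with $\nu$ and $\nu'$ exchanged. The integral formulas give
$$|c(\nu)-c(\nu')|\le\eta\,\ell(V),\qquad |w(\nu)-w(\nu')|\le2\eta\,\ell(G).$$
The energy $e(\nu)$ is the cost of the height obtained by squaring the finite values of $\nu$, so $e$ is continuous too. Since $\max\nu\le c(\nu)$, the set $\mathcal K_1$ is compact.

For $r>0$ we have $c(r\nu)=rc(\nu)$ and $w(r\nu)=rw(\nu)$. Also $c(\nu)=0$ implies $w(\nu)=0$. Hence $w\le\mu c$ everywhere.

By Section 2 there is a quadratic offender $A$. Let $\nu$ be $0$ on $C_V(A)\setminus\{0\}$ and $1$ on $V\setminus C_V(A)$. Then $A\le G_1$, so
$$w(\nu)\ge\ell(A)\ge\ell(V/C_V(A))=c(\nu)>0.$$
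Thus $\mu\ge1$. ∎

Call a height $\nu$ *optimal* if $w(\nu)=\mu\,c(\nu)$.

## 4. Averaging heights

The *midpoint* of two heights $\nu,\nu'$ is the height $\nu^*$ defined by
$$V^*_t=\sum_{a+b\le2t}V_a\cap V'_b.$$
The sum is unchanged if $a$ and $b$ are restricted to the sets $T$ and $T'$ of finite values of $\nu$ and $\nu'$. Hence $\nu^*(v)=\min\{t:v\in V_t^*\}$ exists and is non-negative for $v\ne0$.

**Lemma 3.** *Let $\nu^*$ be the midpoint of $\nu$ and $\nu'$.*

1. *$c(\nu^*)=\frac12(c(\nu)+c(\nu'))$.*
2. *If $\nu\ne\nu'$, then $e(\nu^*)<\frac12(e(\nu)+e(\nu'))$.*
3. *If $\nu,\nu'\le1$, then $\nu^*\le1$ and $V^*_{<1}\le V_{<1}+V'_{<1}$.*
4. *If $G_0=G'_0$, then $w(\nu^*)\ge\frac12(w(\nu)+w(\nu'))$.*

*Proof.* For $(a,b)\in T\times T'$ put
$$M_{ab}=V_a\cap V'_b,\qquad M^-_{ab}=(V_{<a}\cap V'_b)+(V_a\cap V'_{<b}),\qquad n_{ab}=\ell(M_{ab}/M^-_{ab}).$$
Let $D\subseteq T\times T'$ be closed downwards in the product order, and put $V(D)=\sum_{(a,b)\in D}M_{ab}$. We claim that
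$$\ell(V(D))=\sum_{(a,b)\in D}n_{ab}.\tag{3}$$

We use induction on $|D|$. Let $(a,b)$ be maximal in $D$, and put $D'=D\setminus\{(a,b)\}$. Then
$$M^-_{ab}\le V(D')\le V_{<a}+V'_{<b}.$$
If $y\in V_{<a}$, $z\in V'_{<b}$ and $y+z\in M_{ab}$, then $y\in V'_b$ and $z\in V_a$. Hence $V(D')\cap M_{ab}=M^-_{ab}$. This gives $\ell(V(D))=\ell(V(D'))+n_{ab}$, and (3) follows.

The subgroups $V_t$, $V'_t$ and $V^*_t$ are of the form $V(D)$, for the sets $D$ defined by $a\le t$, by $b\le t$, and by $a+b\le2t$. By (3), the costs of $\nu,\nu',\nu^*$ are therefore
$$\sum n_{ab}\,a,\qquad\sum n_{ab}\,b,\qquad\sum n_{ab}\,\frac{a+b}2.$$
This proves part 1. The corresponding formulas for the energies give
$$\tfrac12(e(\nu)+e(\nu'))-e(\nu^*)=\tfrac14\sum n_{ab}(a-b)^2.$$
If the right side vanishes, then $n_{ab}=0$ whenever $a\ne b$. In that case (3) gives $\ell(V_t\cap V'_t)=\ell(V_t)=\ell(V'_t)$ for all $t$, so $\nu=\nu'$. This proves part 2.

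For part 3, note that $V=V_1\cap V_1'\le V_1^*$, and that $a+b<2$ forces $a<1$ or $b<1$.

For part 4, let $r,s\ge0$ and $g\in G_r\cap G'_s$. Then $g-1$ maps $V_a\cap V'_b$ into $V_{a-r}\cap V'_{b-s}$. Hence
$$G_r\cap G'_s\le G^*_{(r+s)/2}.\tag{4}$$
Use the notation of (1) for $\nu$. For a subgroup $K\le G$ and $0\le i\le n$ put
$$\ell_i(K)=\ell\big((K\cap N_i)N_{i+1}/N_{i+1}\big).$$
Each $\ell_i$ is monotone in $K$, and $\sum_i\ell_i(K)=\ell(K\cap G_0)$.

Since $N_i\le G_0=G'_0$, inclusion (4) gives $N_i\le G^*_{d_i/2}$. It also gives $N_i\cap G'_s\le G^*_{(d_i+s)/2}$. Therefore
$$\ell_i(G^*_{u/2})=\ell(N_i/N_{i+1})\quad(0\le u\le d_i),\qquad \ell_i(G^*_{(d_i+s)/2})\ge\ell_i(G'_s)\quad(s\ge0).$$
Integrating, summing over $i$, and using $G'_s\le G_0$, we obtain
$$2w(\nu^*)\ge\sum_i\int_0^\infty\ell_i(G^*_{u/2})\,du\ge\sum_i d_i\,\ell(N_i/N_{i+1})+\int_0^\infty\ell(G'_s)\,ds=w(\nu)+w(\nu').$$
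This proves part 4. ∎

**Proposition 4.** *Let $\mathcal K$ be a compact, $\Gamma$-invariant set of heights which is closed under midpoints and contains an optimal height. Then among the optimal heights in $\mathcal K$ there is one of least energy, and it is fixed by $\Gamma$.*

*Proof.* A minimiser $\nu$ exists by compactness and continuity.

Let $\gamma\in\Gamma$ normalise the stabiliser $G_0$ of $\nu$. Then $\gamma\nu$ is also a minimiser, and its stabiliser in $G$ is again $G_0$. By parts 1 and 4 of Lemma 3, together with (2), the midpoint of $\nu$ and $\gamma\nu$ is optimal. It lies in $\mathcal K$, so part 2 of Lemma 3 forces $\gamma\nu=\nu$.

In particular $N_G(G_0)=G_0$. Since $G$ is a $p$-group, this means $G_0=G$. Every element of $\Gamma$ therefore normalises $G_0$, and so fixes $\nu$. ∎

## 5. Replacement for heights

Fix a height $\nu$. For $d>0$ and $g\in G_d$, the map $g-1$ induces an endomorphism $\sigma_d(g)$ of $\operatorname{gr}V$ which sends $\operatorname{gr}_tV$ to $\operatorname{gr}_{t-d}V$. The identity
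$$gh-1=(g-1)+(h-1)+(g-1)(h-1)$$
shows that $\sigma_d$ is a homomorphism from $G_d$ to the additive group of $\operatorname{End}(\operatorname{gr}V)$. Let $L_d$ be its image. Then $L_d=0$ unless $d$ is one of the depths $d_1,\dots,d_n$.

For $g\in G_d$ and $h\in G_{d'}$, with $d,d'>0$, we have
$$ghg^{-1}h^{-1}-1=\big((g-1)(h-1)-(h-1)(g-1)\big)g^{-1}h^{-1}.$$
The factor $g^{-1}h^{-1}$ preserves $\nu$ and acts trivially on $\operatorname{gr}V$. So the group commutator lies in $G_{d+d'}$, and applying $\sigma_{d+d'}$ shows that
$$xy-yx\in L_{d+d'}\qquad(x\in L_d,\ y\in L_{d'}).\tag{5}$$

**Lemma 5.** *Let $F=\bigoplus_{t>0}F_t$ be non-zero, where $F_t\le\operatorname{gr}_tV$. Put $L_d^F=\{x\in L_d:xF\subseteq F\}$. For $\varepsilon>0$ and $v\neq0$ define*
$$\nu'(v)=\begin{cases}\nu(v)-\varepsilon&\text{if }\bar v\in F,\\ \nu(v)&\text{otherwise.}\end{cases}$$
*If $\varepsilon$ is small enough, then $\nu'$ is a height and*
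$$c(\nu')=c(\nu)-\varepsilon\,\ell(F),\qquad e(\nu')<e(\nu),\qquad w(\nu')\ge w(\nu)-\varepsilon\sum_{d>0}\ell(L_d/L_d^F).$$

*Proof.* Consider the finite set consisting of $0$ and all numbers $\nu(v)$ and $\nu(v)-\nu(u)$ with $u,v\ne0$. It contains every depth. Take $\varepsilon$ smaller than the distance between any two distinct members of this set.

Then $\nu'\ge0$ on $V\setminus\{0\}$, because $F$ has no component in degree $0$. The filtration of $\nu'$ is obtained by inserting the preimage of $F_t$ between $V_{<t}$ and $V_t$, at level $t-\varepsilon$. So $\nu'$ is a height, and the assertions about $c$ and $e$ follow.

Let $d=d_i>0$, let $g\in N_i$, and suppose $u=(g-1)v\ne0$. Then
$$\nu'(v)-\nu'(u)\ge\nu(v)-\nu(u)-\varepsilon\ge d-\varepsilon.$$
Hence $N_i\le G'_{d_i-\varepsilon}$.

Suppose in addition that $\sigma_d(g)\in L_d^F$. We show that $\nu'(v)-\nu'(u)\ge d$.

* If $\nu(v)-\nu(u)>d$, then this difference exceeds $d+\varepsilon$, and the claim follows.
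* If $\nu(v)-\nu(u)=d$, then $\bar u=\sigma_d(g)\bar v$. So $\bar v\in F$ implies $\bar u\in F$, and the claim follows again.

Thus $K_i=\sigma_{d_i}^{-1}(L^F_{d_i})$ is contained in $G'_{d_i}$.

On the interval $d_{i-1}<s\le d_i$ we have $G_s=N_i$. The group $G'_s$ contains $N_i$ there, except possibly on a final subinterval of length $\varepsilon$, where it contains $K_i$. Since $N_i/K_i\cong L_{d_i}/L^F_{d_i}$, integration gives the bound on $w(\nu')$. ∎

## 6. Proof of Theorem A

**Step 1: an invariant top layer.** By Lemmas 2 and 3, Proposition 4 applies to $\mathcal K_1$. It gives a $\Gamma$-invariant optimal height of cost $1$. Rescale it to obtain a $\Gamma$-invariant optimal height $\nu_1$ with maximum value $1$. Put
$$U=\{v\in V:\nu_1(v)<1\}.$$
This is a proper $\Gamma$-invariant subgroup of $V$.

**Step 2: a second minimisation.** Let $\mathcal K_2$ be the set of heights that are at most $1$ everywhere and equal to $1$ on $V\setminus U$. It is compact and $\Gamma$-invariant, and it contains $\nu_1$. By part 3 of Lemma 3 it is closed under midpoints.

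Let $\nu$ be an optimal height of least energy in $\mathcal K_2$. By Proposition 4 it is $\Gamma$-invariant. From now on $V_t$, $G_s$ and $L_d$ refer to $\nu$.

**Step 3: $G_1\ne1$.** Suppose that $G_1=1$. Then $L_d=0$ for all $d\ge1$. Choose $v\in V\setminus U$, so that $0\ne\bar v\in\operatorname{gr}_1V$, and put
$$F=\bigoplus_{d>0}L_d\bar v,\qquad\text{where } L_d\bar v\le\operatorname{gr}_{1-d}V.$$
All non-zero components of $F$ have degree strictly between $0$ and $1$.

Suppose first that $F=0$. Then every $L_d$ annihilates $\langle\bar v\rangle$. Applying Lemma 5 to $\langle\bar v\rangle$ gives a height $\nu'$ with
$$w(\nu')\ge w(\nu)=\mu\, c(\nu)>\mu\, c(\nu'),$$
contrary to (2). Hence $F\ne0$.

Let $x\in L_d$ with $x\bar v=0$. For any $y\in L_{d'}$, relation (5) gives
$$x(y\bar v)=(xy-yx)\bar v\in L_{d+d'}\bar v\subseteq F.$$
So $L_d^F$ contains the kernel of the map $L_d\to L_d\bar v$, $x\mapsto x\bar v$. Consequently
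$$\sum_{d>0}\ell(L_d/L_d^F)\le\sum_{d>0}\ell(L_d\bar v)=\ell(F).$$

Apply Lemma 5 to $F$. Since $\mu\ge1$, the resulting height $\nu'$ satisfies
$$w(\nu')\ \ge\ \mu\,c(\nu)-\varepsilon\,\ell(F)\ \ge\ \mu\big(c(\nu)-\varepsilon\,\ell(F)\big)\ =\ \mu\,c(\nu').$$
Thus $\nu'$ is optimal. It lies in $\mathcal K_2$, because $F$ has no component in degree $1$. But $e(\nu')<e(\nu)$, which contradicts the choice of $\nu$. Therefore $G_1\ne1$.

**Step 4: conclusion.** Since $V=V_1$, we have $[V,G_1]\le V_0$ and $[V_0,G_1]\le V_{-1}=0$. So $G_1$ is quadratic. It is normalised by $\Gamma$, because $\nu$ is $\Gamma$-invariant. In particular, $G_1$ is a non-trivial normal subgroup of the $p$-group $G$. Hence
$$Q=G_1\cap\Omega_1(Z(G))$$
is non-trivial, quadratic and normalised by $\Gamma$. ∎

**Remark.** One cannot also require the invariant quadratic subgroup to be an offender. Let $p\ge5$ and let $V$ be the natural module for $O_6^+(p)$. Let $P$ be the stabiliser of a totally singular $2$-space $X$, and let $G=O_p(P)$, an extraspecial group of order $p^5$.

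For a totally singular $3$-space $W>X$, the isometries acting trivially on $W$ and $V/W$ form an offender of order $p^3$ in $G$. Since $P$ is irreducible on $G/Z(G)$, the only non-trivial $P$-invariant quadratic subgroup of $G$ is $Z(G)$. It has order $p$, whereas $|V:C_V(Z(G))|=p^2$.

## 7. Proofs of Theorem B and Corollary C

We first recall the standard source of offenders. Let $V$ be a normal elementary abelian subgroup of a $p$-group $S$. Let $A$ have largest order among the abelian subgroups of $S$, or among the elementary abelian subgroups of $S$. Then $VC_A(V)$ is a subgroup of the same kind, so
$$|A|\ge|VC_A(V)|=\frac{|V||C_A(V)|}{|V\cap A|}\ge\frac{|V||C_A(V)|}{|C_V(A)|}.$$
Hence
$$\text{the image of $A$ in $S/C_S(V)$ is trivial or is an offender on $V$.}\tag{6}$$

*Proof of Theorem B.* We follow the reduction in [GHL, GHM2]. Put $Y=\mathcal Y(S)$. If $B$ is an abelian normal subgroup of $S$, then $1\le B$ is a $2$-series, so $B\le Y$. A maximal such $B$ is self-centralising, so $C_S(Y)=Z(Y)$. Thus $V=\Omega_1(C_S(Y))$ is a normal elementary abelian subgroup of $S$.

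Suppose $N\trianglelefteq S$ and $[V,N,N]=1$. Since $Y$ centralises $V$, we can append $NY$ to a $2$-series ending in $Y$. Hence $N\le Y$. It follows that $C_S(V)=Y$, and that $S/Y$ has no non-trivial normal subgroup acting quadratically on $V$.

By Theorem A, $S/Y$ contains no offender on $V$. Now (6) shows that $J_e(S)$ and $J_o(S)$ lie in $Y$.

Every elementary abelian subgroup of largest order therefore centralises $V$, and so contains $V$. Thus $V\le\Omega_1(Z(J_e(S)))$, and
$$C_S(\Omega_1(Z(J_e(S))))\le C_S(V)=Y.\qquad∎$$

*Proof of Corollary C.* By Theorem A, $S/C_S(V)$ contains no offender. By (6), $J_e(S)\le C_S(V)$, so $J_e(S)=J_e(C_S(V))$. This is a characteristic subgroup of the Sylow $p$-subgroup $C_S(V)$ of $C_X(V)\trianglelefteq X$. The Frattini argument gives the factorisation. ∎

## 8. Proof of Theorem D

This section does not use Sections 3–7. It uses the following known fact [CD, Ti].

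**Lemma 6.** *Let a $p$-group $A$ act on an abelian $p$-group $M$. Among the subgroups $D\le A$ that maximise $|D||C_M(D)|$ there is a largest and a smallest. If $A$ is abelian, the smallest one satisfies $[M,D,D]=0$.*

*Proof.* For subgroups $D,D'$ we have
$$|\langle D,D'\rangle||D\cap D'|\ge|D||D'|,\qquad |C_M(\langle D,D'\rangle)||C_M(D\cap D')|\ge|C_M(D)||C_M(D')|.$$
So the maximisers are closed under joins and intersections. The last assertion follows from Lemma 1. ∎

Suppose that Theorem D fails for $G$ and $V$. Replacing $H$ by the largest maximiser in $G$, we may assume that $1\ne H\trianglelefteq G$. Let $B$ be maximal among the abelian subgroups of $H$ that are normal in $G$. Then $C_H(B)=B$, since otherwise an element of $C_H(B)\setminus B$ that is central in $G$ modulo $B$ would enlarge $B$.

We construct a group $U$ satisfying both $|U|\le|H|$ and $|H|<|U|$.

**The inequality $|U|\le|H|$.** The span of $B$ in $\operatorname{End}(V)$ is a commutative local algebra $\mathbb F_p\oplus\mathfrak m$, on which $G$ acts by conjugation. Apply Lemma 6 to the abelian $p$-group $1+\mathfrak m$ acting on $V$. Let $D_0$ be the smallest maximiser, and put $C=C_V(D_0)$.

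By maximality, $D_0=1+\mathfrak a$, where $\mathfrak a=\{a\in\mathfrak m:aC=0\}$. The ideal $\mathfrak a$ is $G$-invariant because $D_0$ is unique, and $\mathfrak a^2=0$ because $D_0$ is quadratic. Put
$$R=(\mathbb F_p\oplus\mathfrak m)/\mathfrak a,\qquad U=1+\mathfrak m/\mathfrak a\le R^\times.$$
Since $C_V(1+\mathfrak m)=C_V(B)$, we get
$$|U|=|(1+\mathfrak m):D_0|\le|C:C_V(B)|\le|V:C_V(H)|\le|H|.\tag{7}$$

We also record the following.

$(*)$ *If $I$ is a $G$-invariant ideal of $R$ with $I^2=0$, then no element of $B\setminus\{1\}$ maps into $1+I$.*

Indeed, the elements of $B$ mapping into $1+I$ form a normal subgroup of $G$. If it were non-trivial, it would contain some $z\in Z(G)$ of order $p$. Then $(z-1)^2\in\mathfrak a$, so $(z-1)^4=0$, contrary to assumption. Taking $I=0$, we may regard $B$ as a subgroup of $U$.

**The inequality $|H|<|U|$.** Choose normal subgroups $1=B_0<B_1<\dots<B_n=B$ of $G$, each of index $p$ in the next. Let $R_i=\mathbb F_p\oplus\mathfrak m_i$ be the span of $B_i$ in $R$, with maximal ideal $\mathfrak m_i$. Put
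$$H_i=C_H(B_i),\qquad M_i=(1+\mathfrak m_i)B/B,\qquad \Sigma_i=\{r\in R_i:r\mathfrak m_i=0\}.$$
Then $H_1=H$, $H_n=B$ and $M_n=U/B$. For $i\ge1$ we have $0\ne\Sigma_i\subseteq\mathfrak m_i$, so $\Sigma_i^2=0$. By $(*)$,
$$B\cap(1+\Sigma_iR)=1.\tag{8}$$
In particular $M_1\ne1$. We claim that
$$|H_i:H_{i+1}|\le|M_{i+1}:M_i|\qquad(1\le i<n).\tag{9}$$
Multiplying these inequalities gives $|H:B|<|U:B|$, which contradicts (7). It remains to prove (9).

Write $B_{i+1}=B_i\langle x\rangle$. For $h\in H_i$ write $hxh^{-1}=xb_h$ with $b_h\in B_i$. The map $h\mapsto b_h$ is a homomorphism with kernel $H_{i+1}$. Thus $A=H_i/H_{i+1}$ is abelian. It acts on $M_{i+1}$ and centralises $M_i$.

Suppose (9) fails. Then $|A||C_{M_{i+1}}(A)|>|M_{i+1}|$. By Lemma 6, the smallest maximiser $D\le A$ is non-trivial, $G$-invariant and quadratic on $M_{i+1}$. The group
$$E=\{b_h:h\in D\}=[D,B_{i+1}]$$
is a non-trivial normal subgroup of $G$. Let $I$ be the ideal of $R_i$ generated by the elements $1-b$ with $b\in E$. Applying $(*)$ to $IR$ shows that $I^2\ne0$.

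Take $j\ge0$ maximal with $\mathfrak m_i^jI^2\ne0$. There are then $r\in\mathfrak m_i^j$ and $b,b'\in E$ with
$$0\ne r(1-b)(1-b')\in\Sigma_i.$$
If $j=0$ we take $r=-1$. Since $p$ is odd, $1-r$ is a unit in every case.

For $y\in B_i$ put $u(y)=1+r(xy-1)\in1+\mathfrak m_{i+1}$. Conjugation by $h\in H_i$ sends $u(y)$ to $u(yb_h)$. As $D$ is quadratic on $M_{i+1}$, the element
$$\frac{u(1)\,u(bb')}{u(b)\,u(b')}=1+\frac{(1-r)x}{u(b)\,u(b')}\;r(1-b)(1-b')$$
lies in $B$. It is a non-identity element of $1+\Sigma_iR$, contrary to (8). This proves (9), and with it Theorem D. ∎

**Corollary 7.** *If $p\ge5$ and $S\ne1$ is a $p$-group, then $|S:\mathfrak X(S)|<|\Omega_1(Z(\mathfrak X(S)))|$.*

*Proof.* We may assume that $G=S/\mathfrak X(S)$ is non-trivial. Put $V=\Omega_1(Z(\mathfrak X(S)))$. By [GHL, Lemma 2.2], every $z\in Z(G)$ of order $p$ has $(z-1)^{p-1}V\ne0$. So $V$ is faithful, and no such $z$ satisfies $(z-1)^4V=0$. Theorem D with $H=G$ gives $|G||C_V(G)|<|V|$. ∎

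## References

[C] A. Chermak, Fusion systems and localities, *Acta Math.* 211 (2013), 47–139.

[CD] A. Chermak and A. Delgado, A measuring argument for finite groups, *Proc. Amer. Math. Soc.* 107 (1989), 907–914.

[DA1] J. Duan and L. An, The Quadratic Conjecture and $p$-groups of maximal class, arXiv:2610.34718 (2026).

[DA2] J. Duan and L. An, Quadratic elements in finite $p$-groups and applications to Oliver's $p$-group conjecture, arXiv:2611.15156 (2026).

[GHL] D. J. Green, L. Héthelyi and M. Lilienthal, On Oliver's $p$-group conjecture, *Algebra Number Theory* 2 (2008), 969–977.

[GHM1] D. J. Green, L. Héthelyi and N. Mazza, On Oliver's $p$-group conjecture: II, *Math. Ann.* 347 (2010), 111–122.

[GHM2] D. J. Green, L. Héthelyi and N. Mazza, On a strong form of Oliver's $p$-group conjecture, *J. Algebra* 342 (2011), 1–15.

[GlL] G. Glauberman and J. Lynd, Control of fixed points and existence and uniqueness of centric linking systems, *Invent. Math.* 206 (2016), 441–484.

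[GrL] D. J. Green and J. Lynd, Weak closure and Oliver's $p$-group conjecture, arXiv:1112.2279.

[HSZ] L. Héthelyi, M. Szőke and A. Zalesski, On $p$-stability in groups and fusion systems, arXiv:1701.02008.

[K] G. R. Kempf, Instability in invariant theory, *Ann. of Math.* 108 (1978), 299–316.

[L] J. Lynd, 2-subnormal quadratic offenders and Oliver's $p$-group conjecture, arXiv:1112.1467.

[O1] B. Oliver, Equivalences of classifying spaces completed at odd primes, *Math. Proc. Cambridge Philos. Soc.* 137 (2004), 321–347.

[O2] B. Oliver, Existence and uniqueness of linking systems: Chermak's proof via obstruction theory, *Acta Math.* 211 (2013), 141–175.

[Th] J. G. Thompson, A replacement theorem for $p$-groups and a conjecture, *J. Algebra* 13 (1969), 149–151.

[Ti] F. G. Timmesfeld, A remark on Thompson's replacement theorem and a consequence, *Arch. Math.* 38 (1982), 491–495.
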